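\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Cp}{\mathbb{C}_p}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\en}{en}
\DeclareMathOperator{\tr}{tr}

\title[Stable bundles which come from no representation]{Stable bundles over a $p$-adic curve which come from no representation: the spherically complete case}
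\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Faltings asked whether every semistable Higgs bundle of degree zero on a $p$-adic curve comes from a representation of the fundamental group. Deninger and Werner asked whether every semistable vector bundle of degree zero has potentially strongly semistable reduction. We show that for $p\geq5$ both answers are negative over the spherical completion of $\Cp$, a field with the same residue field and value group as $\Cp$. The examples are stable bundles of rank two on $z^2=w^6+1$, with trivial determinant and stable reduction. It follows that the answer to Faltings' question is negative on every hyperelliptic curve over this field. The obstruction is an energy, which we compute from the Frobenius instabilities along a Higgs--de Rham flow and which turns out to be irrational. The questions over $\Cp$ itself are not decided here.
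\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth projective curve over a complete algebraically closed extension $C$ of $\Q_p$. The $p$-adic Simpson correspondence (see \cite{Fa}, \cite{He3}) embeds the continuous representations $\pi_1(X)\to GL_r(C)$ into the category of Higgs bundles over $X$. For $C=\Cp$, Faltings asked whether every semistable Higgs bundle of degree zero lies in the image. When the Higgs field is zero, this would be a $p$-adic version of the theorem of Narasimhan and Seshadri. Deninger and Werner \cite{DW1}, \cite{DW2} attach a representation to every bundle of degree zero with \emph{potentially strongly semistable reduction}, that is, with a strongly semistable reduction on some model of some finite cover of $X$. They asked whether every semistable bundle of degree zero has this property.

Xu \cite{Xu} describes the image of the correspondence in terms of such reductions. Xu and Zhu \cite{XZ} construct representations for semistable Higgs bundles of rank two and degree zero with nonzero nilpotent Higgs field, for a suitable lifting of the curve. They record that the question is open in higher rank even for vector bundles. Over a general $C$ there is a known obstruction in rank one: a line bundle comes from a character if and only if it is topologically torsion (see \cite{He2}). For line bundles of degree zero on a curve with good reduction, this obstruction vanishes when the residue field of $C$ is $\bar{\mathbb F}_p$.

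A counterexample has to exclude all models over all finite covers. A single Frobenius instability of one reduction is not enough, since it may disappear over a cover (see \cite{HW}). Our starting point is the theorem of Sheng, Zhang and Zuo \cite{SZZ} on the bundles of unitary type over a quaternionic Shimura curve. Certain of them are stable, a Frobenius pull-back is unstable with graded object the uniformizing Higgs bundle, and the inverse Cartier transform of the latter is again of unitary type. So the instability recurs, with a fixed period. We show that such a periodicity is \emph{necessary} for potentially strongly semistable reduction, and that it can fail.

\begin{theorem}[Theorem \ref{main}]\label{thm1}
Let $p\geq5$, let $C$ be the spherical completion of $\Cp$, and let $X$ be the curve $z^2=w^6+1$ over $C$. There is a stable bundle $E$ of rank two over $X$, with trivial determinant and with stable reduction, such that:
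\begin{itemize}
\item[(i)] $E$ does not have potentially strongly semistable reduction.
\item[(ii)] Neither $E$ nor its pull-back to any finite cover of $X$ comes from a continuous representation of the fundamental group.
\end{itemize}
\end{theorem}

The bundle is a Hecke modification of $\omega_X\oplus\omega_X$ at four points. On this curve every line bundle of degree zero does come from a character, so the failure is a non-abelian one. A theorem of Bogomolov and Tschinkel carries it to many other curves.

\begin{theorem}[Corollary \ref{hyperelliptic}]\label{thm2}
Let $p$ and $C$ be as above. Every hyperelliptic curve of genus at least two over $C$, in particular every curve of genus two, carries a stable bundle of degree zero which comes from no representation. There is no assumption on the reduction of the curve.
\end{theorem}

The proof rests on a formula which holds for any curve over $W(\bar{\mathbb F}_p)$ with good reduction (Proposition \ref{step} and Theorem \ref{periodicity}). Suppose that the $N$-th term of the flow is destabilized by a line bundle $L$. Then the model of $E$ can be modified to depth $p^{-N}$ over a finite cover. The new model is described by an inverse Cartier transform, and the Monge--Amp\`ere energy of $\PP(E)$ changes by exactly $\deg L\cdot p^{-2N}$. If the instabilities occur at the times $N_0<N_1<\cdots$, then a strongly semistable model must have energy
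\[
\deg L\cdot\sum_{n\geq0}p^{-2N_n}.
\]
On the other hand, the energy of a model lies in the value group $\Q$ of $C$. We construct bundles for which the gaps $N_{n+1}-N_n$ form any prescribed sequence of sufficiently large integers.

Spherical completeness is used once, to find a point in a nested sequence of discs. The argument gives no example over $\Cp$, the field for which the two questions were first posed. It shows that a positive answer there must use a property of $\Cp$ which is not shared by its immediate extensions.

Several ingredients are borrowed. The flow is the Higgs--de Rham flow of Lan, Sheng and Zuo \cite{LSZ2}, here with an extension class inserted at each unstable step. The modifications follow Langton \cite{La}. The computation with $p$-th roots in \S\ref{cartier} is of the kind used by Faltings \cite{Fa0} for Fontaine--Laffaille modules. The energy is a non-archimedean Donaldson functional. S.-W. Zhang \cite{Zh} studies such functionals and proposes a Narasimhan--Seshadri theorem for metrics which need not come from models; our theorem concerns metrics which do. Finally, as we recall it, a preprint of Andreatta \cite{An} proposes the Frobenius instability of a stable reduction as an obstruction over $\Cp$. We could not consult it and make no use of it.

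In \S\ref{energy} we introduce the energy and derive the obstruction. In \S\ref{cartier} we relate the modification of a model to the inverse Cartier transform. The flow over the curve $z^2=w^6+1$ in char $p$ is analyzed in \S\ref{flow}. The examples are constructed in \S\ref{examples}.

\medskip
{\bf Notations and Conventions.}
\begin{itemize}
\item[(i)] Throughout, $p\geq5$, $k=\bar{\mathbb F}_p$ and $W=W(k)$. The field $C$ is a complete algebraically closed extension of $\Q_p$ with residue field $k$ and value group $\Q$, where $p$ has valuation one. The spherical completion of $\Cp$ is such a field. Its ring of integers is $\oo\supset W$. We fix a multiplicative system of elements $p^a\in C$, $a\in\Q$. Closed discs have radii in $|C^\times|$.
\item[(ii)] For an $\oo$-scheme $Z$ and $0<a\leq1$ we put $Z_a=Z\otimes\oo/p^a$ and $Z_0=Z\otimes k$. The absolute Frobenius of a scheme of char $p$ is $F$.
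\item[(iii)] $\cX$ is the base change to $\oo$ of a smooth projective curve over $W$ with geometrically connected fibers. Its generic fiber is $X$, its special fiber is $X_0$, and its relative canonical bundle is $\omega$. Note that $\cX_a=X_0\otimes_k\oo/p^a$.
\item[(iv)] A finite cover of $X$ is a finite morphism from a smooth connected projective curve. It may be ramified. Projective bundles parametrize quotients.
\item[(v)] A bundle $E$ over $X$ \emph{comes from a representation} if the Higgs bundle $(E,0)$ lies in the image of the $p$-adic Simpson correspondence. Equivalently, $E$ becomes trivial over the pro-finite-\'etale universal cover of $X$ (see \S5 of \cite{He1}).
\end{itemize}

\section{Models over finite covers and their energy}\label{energy}

Let $E$ be a vector bundle over $X$. A \emph{model} of $E$ consists of a finite cover $Y\to X$, a proper flat $\oo$-scheme $\cY$ with generic fiber $Y$, and a vector bundle $\Lambda$ over $\cY$ extending $E_Y$. By semistable reduction, any finite set of models can be pulled back to a common projective $\cY$ which maps to $\cX$ and has reduced special fiber. We do so without further mention.

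A model is \emph{strongly semistable} if, on the normalization of each irreducible component of $\cY_0$, all iterated Frobenius pull-backs of $\Lambda$ are semistable. We put no condition on the degrees. The bundle $E$ has \emph{potentially strongly semistable reduction} if it has such a model.

Let $\pi:\cX^+\to\cX$ be the normalization of $\cX$ in an algebraic closure of $C(X)$. A \emph{lattice} of $E$ is a vector bundle over $\cX^+$ extending $\pi^*E$. The scheme $\cX^+$ is a cofiltered limit of finite $\cX$-schemes which are flat over $\oo$ and have smooth connected generic fiber. Hence any finite collection of lattices, and of morphisms between them or between their reductions, descends to models.

Let $R^+$ be the ring of functions of $\cX^+$ over an affine open subset of $\cX$. It is normal and contains a $p$-th root of each of its elements. So for $0<a\leq1$ the map $x\mapsto x^p$ is an isomorphism $R^+/p^{a/p}\to R^+/p^a$. We obtain isomorphisms of schemes
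\begin{equation}\label{Phi}
\Phi:\cX^+_a\longrightarrow\cX^+_{a/p}.
\end{equation}

For $C=\Cp$, statements of the following kind are known (see \cite{Xu}). We give a proof for our $C$.

\begin{lemma}\label{rep}
Let $\cE$ be a vector bundle over $\cX$ with generic fiber $E$. If the pull-back of $E$ to a finite cover $Y$ comes from a representation, then $E$ has a lattice which is trivial modulo $p$. In particular $E$ has potentially strongly semistable reduction.
\end{lemma}

\begin{proof}
By \eqref{Phi}, the adic generic fiber $Z$ of the $p$-adic completion of $\cX^+$ is a perfectoid space. It is covered by finitely many affinoids with rings of functions $\widehat{R^+}[1/p]$. The generic fiber of $\cX^+$ dominates the tower of connected finite \'etale covers of $Y$. So $Z\to X$ factors through the universal cover of $Y$, and $E$ is trivial over $Z$.

Multiplying a basis by a power of $p$, we get global sections $s_1,\dots,s_r$ of the $p$-adic completion of $\pi^*\cE$, where $r$ is the rank, whose span contains $p^N$ times this completion for some $N$. Let $\Lambda\subset\pi^*\cE$ be the inverse image of the submodule of $\pi^*\cE/p^N$ generated by the $s_i$. It agrees with $\pi^*\cE$ on the generic fiber.

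Over an affine open subset where $\cE$ is free, choose sections $s_i'$ of $\pi^*\cE$ with $s_i'\equiv s_i$ modulo $p^{N+1}$. Their matrix $S$ satisfies $ST=p^N(1+pM)$ for some matrices $T,M$ over $R^+$. Where $\det(1+pM)$ is invertible, and so along the special fiber, the $s'_i$ form a basis of $\Lambda$. Thus $\Lambda$ is a lattice. Since $p^{N+1}\pi^*\cE\subset p\Lambda$, the classes of the $s_i'$ in $\Lambda/p$ do not depend on the choices. They give a global basis of $\Lambda/p$.
\end{proof}

From now on $E$ has rank two and degree zero. A model $\Lambda$ defines a model metric $\phi_\Lambda$ on the line bundle $\cO(1)$ over the surface $\PP(E_Y)$. We recall the facts about model metrics which we need; see \cite{BE}, in particular \S\S5, 8, 9, for arbitrary complete valued fields. Metrics are written additively, with logarithms to the base $p$, and models are allowed to be $\Q$-line bundles.

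Let $\cP$ be a projective flat model of $\PP(E_Y)$ with reduced special fiber. Each irreducible component $Z$ of $\cP_0$ defines a point $x_Z$ of the Berkovich space. If $\phi_1,\phi_2$ are given by line bundles $M_1,M_2$ on $\cP$, then
\[
dd^c\phi_1\wedge dd^c\phi_2=\sum_Z(M_1\cdot M_2\cdot Z)\,\delta_{x_Z}.
\]
The total mass is the intersection number on the generic fiber. The measure is positive if $\phi_1,\phi_2$ are \emph{semipositive}, that is, if $M_1,M_2$ are nef on $\cP_0$. If $\phi,\phi'$ are given by models $M,M'$ of the same line bundle, then $\phi'-\phi$ is a bounded function. Its value at $x_Z$ is the number $a\in\Q$ such that $M'=p^{-a}M$ at the generic point of $Z$.

For model metrics $\phi,\phi'$ on $\cO(1)$ we define the \emph{energy}
\[
\en(\phi',\phi)=\frac1{\deg(Y/X)}\sum_{i=0}^2\int(\phi'-\phi)\,(dd^c\phi)^i\wedge(dd^c\phi')^{2-i}.
\]
It is a constant multiple of the relative Monge--Amp\`ere energy, so it satisfies
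\begin{equation}\label{cocycle}
\en(\phi'',\phi)=\en(\phi'',\phi')+\en(\phi',\phi).
\end{equation}
By the projection formula it is unchanged when $Y$ is replaced by a finite cover. By the description above, \emph{the energy is a rational number}.

\begin{lemma}\label{modification}
Let $\Lambda$ be a model over $\cY$, let $\tilde Q$ be an invertible quotient of $\Lambda/p^a$ over $\cY_a$, and let $\Lambda'$ be the kernel of $\Lambda\to\tilde Q$. Then $\Lambda'$ is a model, $|\phi_{\Lambda'}-\phi_\Lambda|\leq a$, and
\[
\en(\phi_{\Lambda'},\phi_\Lambda)=-a\,\frac{\deg(\tilde Q|_{\cY_0})}{\deg(Y/X)}.
\]
\end{lemma}

\begin{proof}
Along the special fiber, $\Lambda$ has local bases $(v_1,v_2)$ such that $(v_1,p^av_2)$ is a basis of $\Lambda'$. This gives the first two assertions.

Let $\cP$ be the blow-up of $\PP(\Lambda)$ along $\PP(\tilde Q)$, whose ideal is locally $(v_1/v_2,p^a)$. It is flat over $\cY$ with reduced fibers, and it dominates $\PP(\Lambda')$. Let $M,M'$ be the pull-backs of the two tautological bundles. Over a component $\Gamma$ of $\cY_0$ there are two components of $\cP_0$, namely $Z=\PP(\Lambda|_\Gamma)$ and $Z'=\PP(\Lambda'|_\Gamma)$. One has $M'=M$ at the generic point of $Z$, and $M'=p^aM$ at the generic point of $Z'$. The restriction of $M$ to $Z'$ is the pull-back of $\tilde Q|_\Gamma$. Hence
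\[
(M^2+M\cdot M'+M'^2)\cdot Z'=0+\deg\tilde Q|_\Gamma+\deg\Lambda'|_\Gamma .
\]
We sum over $\Gamma$. The last terms add up to $\deg E_Y=0$, and the formula follows.
\end{proof}

Fix a line bundle $A$ of relative degree one over $\cX$. Let $\psi$ be the pull-back of its model metric to $\PP(E_Y)$. It is semipositive.

\begin{proposition}\label{obstruction}
Assume that $\det E$ is trivial. Let $\Lambda_0,\Lambda_1,\dots$ be models of $E$, with metrics $\phi_n$, such that:
\begin{itemize}
\item[(i)] $\sup|\phi_n-\phi_0|$ is bounded independently of $n$.
\item[(ii)] $\phi_n+\epsilon_n\psi$ is semipositive, for positive rational numbers $\epsilon_n\to0$.
\end{itemize}
If $E$ has potentially strongly semistable reduction, then $\en(\phi_n,\phi_0)$ converges to a rational number.
\end{proposition}

\begin{proof}
Let $\Lambda$ be a strongly semistable model. For a strongly semistable bundle $V$ of rank two over a curve, $\cO(1)-\frac12\det V$ is nef on $\PP(V)$ (see \cite{Mi}). As $\det E$ is trivial, $\cO(1)-\frac12\det\Lambda$ therefore defines a semipositive model metric $\phi$ on $\cO(1)$.

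Fix $n$, work over a common cover $Y$, and divide all measures by $\deg(Y/X)$. Put $\alpha=dd^c(\phi_n+\epsilon_n\psi)$, $\beta=dd^c\phi$ and $\gamma=dd^c\psi$. The number $\en(\phi_n,\phi)$ is the integral of $\phi_n-\phi$ against
\[
\beta^2+\alpha\beta-\epsilon_n\beta\gamma+\alpha^2-2\epsilon_n\alpha\gamma+\epsilon_n^2\gamma^2 .
\]
All products of two of $\alpha,\beta,\gamma$ are positive measures. On $\PP(E)$ one has $\cO(1)^2=A^2=0$ and $\cO(1)\cdot A=1$. So the six terms have total variations $0,\epsilon_n,\epsilon_n,2\epsilon_n,2\epsilon_n,0$. It follows that
\[
|\en(\phi_n,\phi)|\leq6\epsilon_n\bigl(\sup|\phi_n-\phi_0|+\sup|\phi_0-\phi|\bigr)\longrightarrow0 .
\]
By \eqref{cocycle}, $\en(\phi_n,\phi_0)$ converges to $\en(\phi,\phi_0)\in\Q$.
\end{proof}

\section{Modification of lattices and the inverse Cartier transform}\label{cartier}

In this section we produce sequences of lattices as in Proposition \ref{obstruction}. We keep track of each lattice only modulo a small power of $p$.

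\begin{definition}
Let $m\geq0$ and let $B$ be a vector bundle over $\cX_1$. A lattice $\Lambda$ has \emph{shape} $(m,B)$ if $\Phi^{m*}(\Lambda/p^{1/p^m})\cong\pi^*B$ over $\cX_1^+$.
\end{definition}

For example, if $\cE$ is a bundle over $\cX$, then $\pi^*\cE$ has shape $(0,\cE/p)$.

We first explain how the obstruction to lifting the Frobenius appears on $\cX^+$. Let $U_i$ be an affine open subset of the curve over $W$, with an \'etale coordinate $t_i$. Let $\tilde R_i$ and $R_i$ be its rings of functions modulo $p^2$ and modulo $p$, and let $R_i^+$ be the ring of $\cX^+$ over $U_i$. We write $\iota$ for the structure maps $\tilde R_i\to R_i^+/p^2$ and $R_i\to R_i^+/p$. Let $F_i$ be the lifting of the Frobenius to $\tilde R_i$ with $F_i(t_i)=t_i^p$, and write $F_i(f)=f^p+p\,\delta_i(f)$ with $\delta_i(f)\in R_i$. The map
\[
\tilde R_i[T]/(T^p-t_i)\to\tilde R_i,\qquad f\mapsto F_i(f),\quad T\mapsto t_i,
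\]
is an isomorphism, because it is so modulo $p$ and both sides are flat over $\mathbb Z/p^2$. So the choice of a $p$-th root of $t_i$ in $R_i^+$ gives a ring homomorphism $J_i:\tilde R_i\to R_i^+/p^2$ with $J_i\circ F_i=\iota$. Its reduction $j_i:R_i\to R_i^+/p$ satisfies $j_i(f)^p=\iota(f)$. These maps are compatible with localization.

Over $U_1\cap U_2$, the map $h=(F_1-F_2)/p=\delta_1-\delta_2$ is a derivation along $F$, that is, a section of $F^*T_{X_0}$. These sections form the Deligne--Illusie cocycle, whose class in $H^1(X_0,F^*T_{X_0})$ is also denoted by $h$.

\begin{lemma}\label{roots}
For a function $f$ on the special fiber of $U_1\cap U_2$ one can write
\[
j_2(f)-j_1(f)=p^{1/p}\zeta(f),\qquad\text{with}\quad\zeta(f)^{p^2}\equiv\iota(h(f))\mod p.
\]
\end{lemma}

\begin{proof}
Lift $f$ modulo $p^2$, and let $x_i\in R^+$ represent $J_i(f)$. Applying $J_i$ to $F_i(f)$ gives $\iota(f)\equiv x_i^p+p\,j_i(\delta_if)$ modulo $p^2$. Hence
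\[
x_2^p-x_1^p\equiv p\bigl(j_1(\delta_1f)-j_2(\delta_2f)\bigr)\mod p^2 .
\]
In particular $p$ divides $(x_2-x_1)^p$, so $x_2-x_1=p^{1/p}\zeta$ with $\zeta\in R^+$. By the binomial formula, $x_2^p-x_1^p\equiv p\zeta^p$ modulo $p^{1+1/p}$. Thus $\zeta^p\equiv j_1(\delta_1f)-j_2(\delta_2f)$ modulo $p^{1/p}$. The $p$-th power of this congruence is the assertion.
\end{proof}

We fix the following data for the rest of this section.
\begin{itemize}
\item[(a)] A bundle $\cV$ of rank two over $X_0\otimes k[[\eps]]$, with special fiber $V$. For $\tau$ in the maximal ideal of $\oo$, the substitution $\eps\mapsto\tau$ gives a bundle $\cV(\tau)$ over $\cX_1$. Let $\cV'$ be the pull-back of $\cV$ under the endomorphism which is the Frobenius on $X_0$ and on the coefficients, and which fixes $\eps$. Its special fiber is $F^*V$.
\item[(b)] A line subbundle $L\subset F^*V$, with quotient $Q$. The canonical connection of $F^*V$ induces $\theta:L\to Q\otimes\omega$.
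\item[(c)] An extension of $L$ to a line subbundle of $\cV'/\eps^\mu$, where $\mu\geq1$. Let $\eta\in H^1(X_0,L^{-1}\otimes Q)$ be the obstruction to extending it modulo $\eps^{\mu+1}$.
\end{itemize}
Put $c=\langle h,F^*\theta\rangle\in H^1(X_0,F^*(L^{-1}\otimes Q))$. For an element $s$ of a $k$-algebra, let
\begin{equation}\label{Hs}
0\to F^*Q\to H_s\to F^*L\to0
\end{equation}
be the extension with class $c+sF^*\eta$. The signs of the classes are fixed by the cocycles in the next proof.

For $s\in k$ this bundle has the following meaning. Let $0\to Q\to N\to L\to0$ be the extension with class $s^{1/p}\eta$, with the Higgs field $N\to L\to Q\otimes\omega\to N\otimes\omega$ given by $\theta$. By \cite{LSZ1}, the inverse Cartier transform of \cite{OV} is obtained by regluing $F^*N$ with $\exp\langle h,F^*\theta\rangle$, up to a conventional sign of $\theta$. So $H_s$ is the underlying bundle of $C^{-1}(N,\pm\theta)$.

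\begin{proposition}\label{step}
Let $u\in\oo$ and $\tau=p^{1/(p\mu)}u$. Let $\Lambda$ be a lattice of shape $(m,\cV(\tau))$, and put $a=p^{-m-1}$. Then $\Lambda/p^a$ has an invertible quotient $\tilde Q$ over $\cX^+_a$ such that:
\begin{itemize}
\item[(i)] $F^{(m+1)*}\tilde Q\cong\pi^*Q$ over $\cX_0^+$.
\item[(ii)] For every $n$ with $p^n\geq\mu$, the lattice $\Lambda'=\ker(\Lambda\to\tilde Q)$ has shape $(m+2+n,F^{n*}H_s)$, where $s=u^{\mu p^2}\in\oo/p$.
\end{itemize}
\end{proposition}

\begin{proof}
The argument only uses the transition matrices of $\Lambda$ modulo $p^{1/p^m}$. The isomorphism $\Phi^m$ carries them to matrices modulo $p$, and it carries $p^{b/p^m}$ to $p^b$. So we may assume that $m=0$ and $\Lambda/p=\pi^*\cV(\tau)$.

Cover the special fiber by open sets $U_i$ as above on which $V$, $L$ and $Q$ are free. Let $\mathbf e_i$ be a basis of $\cV$ over $R_i[[\eps]]$, written as a row, and let $\mathbf e_i'$ be the induced basis of $\cV'$. On a typical intersection $U_1\cap U_2$ we have $\mathbf e_2=\mathbf e_1g$ and $\mathbf e'_2=\mathbf e'_1g'$. Here $g'$ is obtained from $g$ by raising the coefficients of its entries to the $p$-th power. Choose $S_i\in GL_2(R_i[[\eps]])$ such that the first vector of $\mathbf e_i'S_i$ generates the given extension of $L$ modulo $\eps^\mu$. Then
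\[
T=S_1^{-1}g'S_2=\begin{pmatrix}T_{11}&T_{12}\\ \eps^\mu r&T_{22}\end{pmatrix}.
\]
At $\eps=0$, the entries $T_{11},T_{22}$ are the transition functions of $L,Q$, and $r$ represents $\eta$.

Extend $j_i$ to $R_i[[\eps]]$ by $\eps\mapsto\tau$. This is possible because $\tau$ is nilpotent modulo $p$. Then $j_i(g')=g(\tau)$ is the transition matrix of $\Lambda/p$. Similarly put $\zeta(\sum f_l\eps^l)=\sum\zeta(f_l)\tau^l$. We use the bases $\mathbf e_i\,j_i(S_i)$ of $\Lambda/p$. By Lemma \ref{roots}, their transition matrix is
\[
j_1(S_1)^{-1}j_1(g')\,j_2(S_2)=j_1(T)\,(1+p^{1/p}Z),\qquad Z=j_1(S_2)^{-1}\zeta(S_2).
\]
Since $\tau^\mu=p^{1/p}u^\mu$, its lower left entry is
\[
p^{1/p}\bigl(u^\mu j_1(r)+j_1(T_{22})Z_{21}\bigr)\mod p^{2/p}.
\]
In particular the first basis vectors generate a line subbundle of $\Lambda/p^{1/p}$. Let $\tilde Q$ be the quotient. It has transition functions $j_1(T_{22})$, and this proves (i).

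Lift the bases to local bases of $\Lambda$. Multiplying the second vectors by $p^{1/p}$ gives local bases of $\Lambda'$. Modulo $p^{1/p}$, their transition matrix is
\[
\begin{pmatrix}j_1(T_{11})&0\\ u^\mu j_1(r)+j_1(T_{22})Z_{21}&j_1(T_{22})\end{pmatrix}.
\]
The transition matrix of $\Phi^{2*}(\Lambda'/p^{1/p^2})$ is obtained by raising all entries to the power $p^2$. We compute it modulo $p^b$, where $b=\min(1,p/\mu)$. Then $\tau^{p^2}$ vanishes, so only the values at $\eps=0$ contribute. By Lemma \ref{roots} the result is the image under $\iota$ of
\[
\begin{pmatrix}T_{11}^p&0\\ s\,r^p+T_{22}^p\bigl((S_2^{(p)})^{-1}h(S_2)\bigr)_{21}&T_{22}^p\end{pmatrix}\Bigg|_{\eps=0},
\]
where $S_2^{(p)}$ is the matrix of $p$-th powers. Now $(S_2^{(p)})^{-1}h(S_2)=\langle h,F^*(S_2^{-1}dS_2)\rangle$. Moreover $S_2^{-1}dS_2$ is the matrix of the canonical connection in the basis $\mathbf e_2'S_2$, so its lower left entry represents $\theta$. Hence the last matrix is a transition matrix of $H_s$.

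We have shown that $\Phi^{2*}(\Lambda'/p^{b/p^2})\cong\pi^*(H_s/p^b)$. Since $p^{-n}\leq b$, we may reduce this modulo $p^{1/p^n}$ and apply $\Phi^{n*}$. This proves (ii).
\end{proof}

\begin{theorem}\label{periodicity}
Assume that $\deg L>0$. Let $u_0,u_1,\dots\in\oo$ and put $\tau_i=p^{1/(p\mu)}u_i$ and $s_i=u_i^{\mu p^2}$. Let $n_0,n_1,\dots$ be integers with $p^{n_i}\geq\mu$, such that
\begin{equation}\label{return}
F^{n_i*}H_{s_i}\cong\cV(\tau_{i+1})\quad\text{over }\cX_1\text{ for all }i\geq0 .
\end{equation}
Let $\cE$ be a bundle over $\cX$ with trivial determinant and $\cE/p\cong\cV(\tau_0)$. If its generic fiber $E$ has potentially strongly semistable reduction, then the sequence $(n_i)$ is eventually periodic.
\end{theorem}

\begin{proof}
Put $m_0=0$ and $m_{i+1}=m_i+2+n_i$. Starting from $\Lambda_0=\pi^*\cE$, Proposition \ref{step} and \eqref{return} give lattices $\Lambda_0\supset\Lambda_1\supset\cdots$, where $\Lambda_i$ has shape $(m_i,\cV(\tau_i))$. Let $\phi_i$ be the metric of $\Lambda_i$.

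The $i$-th modification has depth $p^{-m_i-1}$. Since $\deg Q=-\deg L$, Proposition \ref{step} (i) shows that over a sufficiently large cover $Y$ its quotient $\tilde Q$ has degree $-p^{-m_i-1}\deg L\cdot\deg(Y/X)$. By Lemma \ref{modification},
\[
|\phi_{i+1}-\phi_i|\leq p^{-m_i-1},\qquad\en(\phi_{i+1},\phi_i)=\deg L\cdot p^{-2(m_i+1)} .
\]
In particular condition (i) of Proposition \ref{obstruction} holds.

Choose $l>0$ such that $V\otimes A^l$ is globally generated over $X_0$. Over the special fiber of a sufficiently large model, $F^{m_i*}\Lambda_i$ is the pull-back of $V$. So $\cO(1)+lp^{-m_i}A$ is nef on the special fiber of $\PP(\Lambda_i)$. This is condition (ii) of Proposition \ref{obstruction}. We conclude that
\[
\lim_i\en(\phi_i,\phi_0)=\deg L\cdot\sum_{i\geq0}p^{-2(m_i+1)}
\]
is rational. The sum is an expansion to the base $p^2$ with digits $0$ and $1$. Its digits are therefore eventually periodic, and so are the gaps $m_{i+1}-m_i$.
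\end{proof}

\begin{remark}
Let $E_{\phi_i}$, $2\leq i\leq d$, be one of the bundles of unitary type over the Shimura curve of genus $g$ in Theorem 1.4 (iii) of \cite{SZZ}. By the results of \S7 there, it is destabilized at the times $d-i+1+nd$, $n\geq0$, by line bundles of degree $g-1$. The corresponding series has the rational sum $(g-1)p^{2(i-1)}/(p^{2d}-1)$. This will not be used below.
\end{remark}

\section{The Higgs--de Rham flow over the curve $z^2=w^6+1$ in char $p$}\label{flow}

From now on $\cX$ is the smooth projective curve $z^2=w^6+1$, of genus two. The group $G$ of cube roots of unity acts on it by multiplication on $w$, and this action is defined over $W$. The quotient map $q$ to $\PP^1$ is given by $x=z+w^3$, which satisfies $x-x^{-1}=2w^3$. It is totally ramified at the four points $x_1,\dots,x_4$ where $w\in\{0,\infty\}$. They lie over $x=0,\infty,1,-1$, and we denote their images by the same letters. The divisors of $dw/z$ and $w\,dw/z$ show that
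\begin{equation}\label{canonical}
\omega^2\cong\cO(x_1+\dots+x_4).
\end{equation}

Let $\bar B$ be a bundle of rank two and degree zero over $\PP^1$, with a line $\ell_i$ in its fiber at each $x_i$. We attach to it the $G$-bundle
\[
B=\omega\otimes\{\text{sections of }q^*\bar B\text{ whose value at each }x_i\text{ lies in }\ell_i\}.
\]
By \eqref{canonical} its determinant is trivial. When $\bar B=\cO^2$ and the lines are $0,\infty,1,y\in\PP^1$, we write $B=V_y$ and call $y$ the cross-ratio of the four lines. This defines $V_y$ over any $W$-algebra. In the rest of this section we work over $k$.

Let $\chi_i$ be the character of $G$ on the fiber of $\omega$ at $x_i$. We call a $G$-bundle of rank two and degree zero \emph{admissible} if its fiber at each $x_i$ is $\chi_i\oplus\chi_i^2$, the sum of the two nontrivial characters. The above construction is an equivalence onto the admissible bundles, also in families. This is the usual dictionary between equivariant and parabolic bundles; the inverse is $\bar B=q_*(B\otimes\omega^{-1}(\sum x_i))^G$. The Frobenius pull-back of an admissible bundle is admissible.

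The $G$-stable line subbundles $M\subset B$ correspond to the line subbundles $\bar M\subset\bar B$. If $\bar M$ passes through exactly $r$ of the lines $\ell_i$, then
\begin{equation}\label{degree}
\deg M=3\deg\bar M+r-2 .
\end{equation}
A destabilizing line subbundle is unique, hence $G$-stable. So $B$ is semistable if and only if $\bar B$ is trivial and no three of the lines coincide. In that case $B$ has a \emph{cross-ratio} $y\in\PP^1(k)$. One has $y\in\{0,1,\infty\}$ if and only if $B$ has a $G$-stable line subbundle of degree zero. Otherwise $B\cong V_y$.

A family of admissible bundles over a smooth connected curve $S$, with semistable generic member, thus has a cross-ratio morphism $\beta:S\to\PP^1$. Near a point where the member is semistable and $\beta\notin\{0,1,\infty\}$, the family is isomorphic to the pull-back of $(V_y)$ under $\beta$. The next lemma describes $\beta$ at the unstable members. It reflects the well-known non-separatedness of this moduli problem (see \cite{AL}). Let $\lambda$ be the cross-ratio of $x_1,\dots,x_4$.

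\begin{lemma}\label{unstable}
In such a family let $B$ be an unstable member, over the point $t\in S$. Assume that $B$ has a connection which preserves no line subbundle of positive degree. Then $\beta$ is not constant, and $\beta(t)=\lambda$.
\end{lemma}

\begin{proof}
Let $M\subset B$ be the destabilizing subbundle. The connection induces a nonzero map $M\to(B/M)\otimes\omega$. As $\deg\omega=2$, we get $\deg M=1$, and the map is an isomorphism. So the $G$-line bundle $M^{-1}\otimes(B/M)\otimes\omega$ is trivial as a line bundle, and $G$ acts by one and the same character on its fibers at the four points. This character is $\chi_i^2\neq1$ if $\bar M$ passes through $\ell_i$, and it is trivial otherwise. Hence $r\in\{0,4\}$, and \eqref{degree} forces $r=0$ and $\deg\bar M=1$.

Thus $\bar B=\cO(-1)\oplus\cO(1)$, and $\ell_i$ is the graph of an element $c_i$ of the fiber of $\mathcal Hom(\cO(-1),\cO(1))=T_{\PP^1}$ at $x_i$. The $c_i$ are not the values of a global vector field. For otherwise its graph would give a subbundle of $B$ of degree $-1$ complementary to $M$. Then $M$ would have a connection, which is impossible as $p\nmid\deg M$.

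Now pass to the completed local ring of $S$ at $t$. The subbundle $\cO(-1)$ extends to the family, because $H^1(\bar B(1))=0$. So the family is an extension of $\cO(1)$ by $\cO(-1)$. Its class is $v$ times the class of the Euler sequence, where $v$ lies in the maximal ideal, and $v\neq0$ because the generic member is semistable. We can therefore identify the family with the inverse image of $v\,\cO(1)$ under $\cO^2\to\cO(1)$.

Let $e_1$ span the tautological line at $x_i$, and complete it to a basis $e_1,e_2$ of $k^2$. The fiber of the family at $x_i$ has the basis $e_1,ve_2$. The $i$-th line is spanned by $e_1+\tilde c_i\,ve_2$, where $\tilde c_i$ lifts $c_i$. So on the generic member the four lines are the points $x_i$, displaced modulo $v^2$ by the tangent vectors $v\tilde c_i$. The kernel of the differential of the cross-ratio at $(x_1,\dots,x_4)$ consists of the values of the global vector fields. Hence $\beta-\lambda$ is $v$ times a unit.
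\end{proof}

Let $\Sigma\subset\PP^1(k)$ be the set of those $y$ for which $F^*V_y$ is unstable. It does not meet $\{0,1,\infty\}$, since the Frobenius pull-back of an extension of line bundles of degree zero is semistable. We find points of $\Sigma$ through rational functions with prescribed ramification, following an idea of Mochizuki and Osserman (see \cite{Os}).

\begin{proposition}\label{two}
The set $\Sigma$ has at least two elements. For $y\in\Sigma$ the bundle $V_y$ is stable.
\end{proposition}

\begin{proof}
The second assertion follows from the observation just made. Write $3e=p\pm1$, so that $e\geq2$ and $2e-1<p$. Put $\Pi=x^3-x$ and
\[
D=\Pi\frac{d^2}{dx^2}-(e-1)\Pi'\frac d{dx}+(e-1)(2e-1)x .
\]
Then
\[
Dx^n=(e-1-n)(2e-1-n)x^{n+1}+n(e-n)x^{n-1}.
\]
So $D$ acts on the space of polynomials of degree at most $e-1$. On this space $\tr D=0$ and
\[
\tr D^2=2\sum_{n=1}^{e-1}n(e-n)^2(2e-n)=\frac{(e-1)e(e+1)(2e-1)(2e+1)}{15}.
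\]
For $p=5,7$ this is $6$. For $p\geq11$ all five factors lie between $0$ and $p$. So $\tr D^2\neq0$ in $k$. Since $p\nmid e$, it follows that $D$ has at least two distinct eigenvalues.

Let $P$ be an eigenvector. By the formula for $Dx^n$ it has degree exactly $e-1$. Let $r\leq e-1$ be its order at a point of the affine line. The lowest term of the differential equation gives $r(r-e)=0$ in $k$ at a zero of $\Pi$, and $r(r-1)=0$ elsewhere. So $P$ has simple zeros and is prime to $\Pi$. At a zero of $P$ the equation reads $P''/P'=(e-1)\Pi'/\Pi$, which says that $\Pi^{e-1}/P^2$ has no residue there. The polynomial part of $\Pi^{e-1}/P^2$ has degree $e-1<p-1$. Integrating the partial fraction expansion, we obtain a rational function $f$ with
\[
f'=\Pi^{e-1}/P^2 .
\]
It has simple poles at the zeros of $P$, a pole of order $e$ at $\infty$, and no other poles. Thus $f$ has degree $2e-1$, and it has ramification index $e$ at each $x_i$.

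Let $B$ be the admissible bundle given by $\cO^2$ and the lines $f(x_i)^{1/p}\in\PP^1(k)$. Then $F^*B\otimes\omega^{-p}$ consists of the sections of $\cO^2$ which lie in the line $f(x_i)$ to order $p$ at each $x_i$. The map $f\circ q$ defines a line subbundle of $\cO^2$ of degree $-3(2e-1)$, which agrees with the line $f(x_i)$ to order $3e$ at $x_i$. It gives a line subbundle $L\subset F^*B$ of degree
\[
2p-3(2e-1)-4\max(0,p-3e)=1 .
\]
Since $f\circ q$ is separable, $L$ is not preserved by the canonical connection. If $M\subset B$ were a line subbundle with $\deg M\geq0$, then $F^*M\to F^*B/L$ would vanish, and $L=F^*M$ would be preserved. So $B$ is stable, and $B\cong V_y$ with $y\in\Sigma$.

The destabilizing subbundle of $F^*V_y$ is unique. So $y$ determines $f$ up to an automorphism of the target, and this automorphism fixes $f(\infty)=\infty$. Hence $y$ determines the poles of $f$, and thus $P$ up to a scalar. Distinct eigenvalues therefore give distinct points of $\Sigma$.
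\end{proof}

Let $(V'_t)_{t\in\PP^1}$ be the pull-back of the family $(V_y)$ under the endomorphism which is the Frobenius on $X_0$ and on the constants, and which fixes the parameter. Then $F^*V_y=V'_{y^p}$ for $y$ in any $k$-algebra. The member $V'_0$ is semistable, hence so is the generic member. Let $\beta$ be the cross-ratio morphism of this family, and put
\[
\Psi(y)=\beta(y^p).
\]
Each $V_y$ is semistable, so by Cartier descent the canonical connection of $F^*V_y$ preserves no line subbundle of positive degree. By Lemma \ref{unstable} and Proposition \ref{two}, the morphism $\Psi:\PP^1\to\PP^1$ is not constant, and $\Psi(\Sigma)=\{\lambda\}$.

\begin{proposition}\label{chain}
There are pairwise distinct points $y_0,y_1,\dots$ in $k\setminus\{0,1\}$ with $y_0\in\Sigma$, such that $y_n\notin\Sigma$ and $\Psi(y_n)=y_{n-1}$ for all $n\geq1$.
\end{proposition}

\begin{proof}
If the orbit $\lambda,\Psi(\lambda),\Psi^2(\lambda),\dots$ meets $\Sigma$, consider the first point at which it does so. By Proposition \ref{two} we can choose $y_0\in\Sigma$ different from this point. If the orbit does not meet $\Sigma$, take any $y_0\in\Sigma$. As $\Psi$ is surjective, we can choose $y_{n+1}\in\Psi^{-1}(y_n)$ for all $n$.

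Suppose that $y_1,\dots,y_n\notin\Sigma$. Then the orbit of $y_n$ first meets $\Sigma$ at $y_0$, so $y_n\neq\lambda$. Since $\Psi(\Sigma)=\{\lambda\}$, we get $y_{n+1}\notin\Sigma$. By induction no $y_n$ with $n\geq1$ lies in $\Sigma$. The points are distinct, because $y_n$ first reaches $\Sigma$ after exactly $n$ steps. Finally, the Frobenius pull-back of a $G$-stable line subbundle of degree zero is again one. So $\Psi$ preserves $\{0,1,\infty\}$, and no $y_n$ lies in this set.
\end{proof}

We can now specify the data (a)--(c) of \S\ref{cartier}. Take $\cV=V_{y_0+\eps}$, so that $\cV'=V'_{y_0^p+\eps}$. Let $L\subset F^*V_{y_0}$ be the destabilizing subbundle. As in the proof of Lemma \ref{unstable}, $\deg L=1$, $\deg Q=-1$, and $\theta$ is an isomorphism.

Since $\mathrm{Hom}(L,Q)=0$, an extension of $L$ modulo a power of $\eps$ is unique if it exists. The generic fiber of $\cV'$ is semistable, so by Grothendieck's existence theorem $L$ does not extend to all orders. Let $\mu$ be the largest integer such that $L$ extends modulo $\eps^\mu$. Then $\eta\neq0$. By uniqueness the extension is $G$-stable, so $\eta$ is $G$-invariant. The class $c$ is $G$-invariant as well, because the action of $G$ lifts to $W$. Hence the bundles $H_s$ of \eqref{Hs} form a family of admissible bundles over the affine line.

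\begin{proposition}\label{dominant}
The generic member of the family $(H_s)$ is semistable, and the cross-ratio morphism $\rho$ of this family is not constant.
\end{proposition}

\begin{proof}
For $s\in k$ we have $H_s=C^{-1}(N,\pm\theta)$, where $N$ is the extension with class $s^{1/p}\eta$. This gives $H_s$ a connection with trivial determinant. Its $p$-curvature is nonzero and nilpotent, with kernel $F^*Q$. So $F^*Q$, which has negative degree, is the only line subbundle preserved by the connection.

An isomorphism between two of the Higgs bundles $(N,\theta)$ preserves $Q$, and it acts on $Q$ and on $L$ by the same scalar. It therefore preserves the extension class. Since $\eta\neq0$ and $C^{-1}$ is fully faithful (see \cite{OV}), the flat bundles $H_s$, $s\in k$, are pairwise non-isomorphic.

If $H_s$ is unstable, with destabilizing subbundle $M$, then $M\to(H_s/M)\otimes\omega$ is an isomorphism. So $\PP(H_s)$ is an indigenous bundle with nilpotent $p$-curvature. By a theorem of Mochizuki (Chapter II, Theorem 2.3 in \cite{Mo}), a smooth projective curve of genus at least two in odd characteristic has only finitely many of these. Each of them has only finitely many liftings to a flat bundle with trivial determinant. Hence $H_s$ is semistable for all but finitely many $s$.

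Extend the family to $\PP^1$, with homogeneous coordinates $a,b$, as the extension
\[
0\to F^*Q\boxtimes\cO(1)\to\cH\to F^*L\boxtimes\cO\to0
\]
with class $ac+bF^*\eta$. The member at infinity is $F^*N_\eta$, where $N_\eta$ is the extension of $L$ by $Q$ with class $\eta$. The bundle $N_\eta$ is semistable, since a line subbundle of positive degree would map isomorphically onto $L$. So every member of $\cH$ has a connection as in Lemma \ref{unstable}. If some member is unstable, that lemma shows that $\rho$ is not constant.

Suppose that all members are semistable. Then $\cH$ corresponds to a bundle $\cW$ of rank two over the parameter line, with four line subbundles $\ell_i$. The morphism $\rho$ is given by the two sections $(\ell_1\wedge\ell_2)(\ell_3\wedge\ell_4)$ and $(\ell_1\wedge\ell_3)(\ell_2\wedge\ell_4)$, up to an automorphism of $\PP^1$. They have no common zero, so
\[
\deg\rho=2\deg\cW-\sum_i\deg\ell_i .
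\]
We compute $4c_2-c_1^2$ of $\cH$ in two ways. It vanishes for the pull-back of $\cW$ to $X_0\times\PP^1$, it increases by $2\deg\cW-4\deg\ell_i$ under the elementary modification along $\{x_i\}\times\PP^1$, and it is unchanged by the twist with $\omega$. So it equals $4\deg\rho$. By the exact sequence, it equals minus the self-intersection of a divisor of bidegree $(-2p,1)$, which is $4p$. Thus $\deg\rho=p$ in this case.
\end{proof}

\section{Bundles whose instability is not periodic}\label{examples}

In this section $C$ is the spherical completion of $\Cp$. We keep the notations of \S\ref{flow}.

By Proposition \ref{dominant}, all but finitely many points of $\PP^1(k)$ are of the form $\rho(s)$, with $s\in k$ and $H_s$ semistable. The points $y_n$ are distinct. So there is an integer $n_*$, with $p^{n_*}\geq\mu$, such that for every $n\geq n_*$ we can choose $a_n\in k$ with
\[
H_s\text{ semistable and }\rho(s)=y_n\qquad\text{for }s=a_n^{\mu p^2}.
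\]
The rational function
\[
\gamma_n(u)=\Psi^n\bigl(\rho(u^{\mu p^2})\bigr)-y_0\in k(u)
\]
is not constant, and it vanishes at $a_n$.

Let $u\in\oo/p$ reduce to $a_n$, and put $s=u^{\mu p^2}$. The ring $\oo/p$ is local. None of $y_0,\dots,y_n$ lies in $\{0,1,\infty\}$, and none of $y_1,\dots,y_n$ lies in $\Sigma$. So the local description of families in \S\ref{flow} gives $H_s\cong V_{\rho(s)}$ over $\cX_1$. Applied $n$ more times, it gives
\begin{equation}\label{landing}
F^{n*}H_s\cong V_{\Psi^n(\rho(s))}=V_{y_0+\gamma_n(u)} .
\end{equation}

\begin{lemma}\label{discs}
For every sequence of integers $n_0,n_1,\dots\geq n_*$ there are $u_0,u_1,\dots\in\oo$ such that, for all $i$, the element $u_i$ reduces to $a_{n_i}$ and
\[
\gamma_{n_i}(u_i)\equiv p^{1/(p\mu)}u_{i+1}\mod p .
\]
\end{lemma}

\begin{proof}
A nonconstant convergent power series $\sum_lb_l(u-a)^l$ maps the closed disc with center $a$ and radius $r$ onto the closed disc with center $b_0$ and radius $\max_{l\geq1}|b_l|r^l$. Since the center can be moved and $|C^\times|$ is divisible, every closed subdisc of the image is the image of a closed subdisc.

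Lift $a_n$ to $\tilde a_n\in W$. Lift the Taylor series of $\gamma_n$ at $a_n$ to a power series $\tilde\gamma_n$ in $u-\tilde a_n$, with coefficients in $W$ and without constant term. It converges on the residue class of $a_n$, and one of its coefficients is a unit. So there is a closed disc $D_n$ in this residue class which $g_n=p^{-1/(p\mu)}\tilde\gamma_n$ maps onto $\oo$.

We construct closed discs $\Delta_0=D_{n_0}\supset\Delta_1\supset\cdots$ such that $g_{n_{i-1}}\circ\dots\circ g_{n_0}$ is defined on $\Delta_i$ and maps it onto $D_{n_i}$. Given $\Delta_i$, the composite $g_{n_i}\circ\dots\circ g_{n_0}$ maps it onto $\oo\supset D_{n_{i+1}}$, so $\Delta_{i+1}$ exists. As $C$ is spherically complete, there is a point $u_0\in\bigcap_i\Delta_i$. We put $u_{i+1}=g_{n_i}(u_i)$.
\end{proof}

\begin{theorem}\label{main}
There are uncountably many $y\in\oo$ for which the generic fiber $E$ of $V_y$ has the following properties. It is stable, with trivial determinant and stable reduction. It does not have potentially strongly semistable reduction. No pull-back of $E$ to a finite cover of $X$ comes from a representation.
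\end{theorem}

\begin{proof}
Choose a sequence $n_i\geq n_*$ which is not eventually periodic, for example $n_i=n_*+i$. Let $u_i$ be as in Lemma \ref{discs}, let $\tilde y_0\in W$ lift $y_0$, and put
\[
y=\tilde y_0+p^{1/(p\mu)}u_0,\qquad\cE=V_y .
\]
The determinant of $\cE$ is trivial by \eqref{canonical}. Its special fiber $V_{y_0}$ is stable by Proposition \ref{two}, so $E$ is stable too.

In the notation of Theorem \ref{periodicity} we have $\cE/p=\cV(\tau_0)$. Condition \eqref{return} holds by \eqref{landing} and Lemma \ref{discs}. So that theorem shows that $E$ does not have potentially strongly semistable reduction. The last property follows from Lemma \ref{rep}.

The $a_n$ are pairwise distinct. So $u_0$ determines $n_0$, then $u_1=g_{n_0}(u_0)$ determines $n_1$, and so on. Hence distinct sequences give distinct points $y$, and there are uncountably many sequences to choose from.
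\end{proof}

\begin{corollary}\label{hyperelliptic}
Let $X'$ be a smooth connected projective curve over $C$ with a connected finite \'etale cover which maps onto $X$. Then $X'$ carries a stable bundle of degree zero which comes from no representation. This applies to every hyperelliptic curve of genus at least two.
\end{corollary}

\begin{proof}
Let $\alpha:Y\to X'$ be such a cover, which we may take to be Galois. Let $E_Y$ be the pull-back of the bundle of Theorem \ref{main}. Since $C$ has characteristic zero, $E_Y$ is polystable of degree zero. The pull-back $\alpha^*\alpha_*E_Y$ is the direct sum of the Galois conjugates of $E_Y$. So $\alpha_*E_Y$ is a direct sum of stable bundles of degree zero.

Coming from a representation is preserved by direct sums and by pull-backs. It is also preserved by direct summands, because the correspondence is fully faithful. If all stable summands of $\alpha_*E_Y$ came from representations, then so would $E_Y$. This contradicts Theorem \ref{main}.

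Bogomolov and Tschinkel (\S4 of \cite{BT}) proved that, over an algebraically closed field of characteristic different from $2$ and $3$, every hyperelliptic curve of genus at least two has a finite \'etale cover which maps onto the curve $v^6=t(1-t)$. This curve is $(2t-1)^2=1-4v^6$, which is isomorphic to $X$.
\end{proof}

\begin{thebibliography}{LSZ2}

\bibitem[An]{An} F. Andreatta, On a $p$-adic version of Narasimhan and Seshadri's theorem, arXiv:2406.12766.

\bibitem[AL]{AL} D. Arinkin, S. Lysenko, On the moduli of $SL(2)$-bundles with connections on $\PP^1\setminus\{x_1,\dots,x_4\}$, Int. Math. Res. Not. 1997.

\bibitem[BT]{BT} F. Bogomolov, Y. Tschinkel, Unramified correspondences, Contemp. Math. 300 (2002); arXiv:math/0202223.

\bibitem[BE]{BE} S. Boucksom, D. Eriksson, Spaces of norms, determinant of cohomology and Fekete points in non-Archimedean geometry, Adv. Math. 378 (2021), 107501.

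\bibitem[DW1]{DW1} C. Deninger, A. Werner, Vector bundles on $p$-adic curves and parallel transport, Ann. Sci. \'Ecole Norm. Sup. 38 (2005), 553--597.

\bibitem[DW2]{DW2} C. Deninger, A. Werner, Vector bundles on $p$-adic curves and parallel transport II, arXiv:0902.1437.

\bibitem[Fa1]{Fa0} G. Faltings, Crystalline cohomology and $p$-adic Galois-representations, in: Algebraic analysis, geometry, and number theory, Johns Hopkins Univ. Press, 1989.

\bibitem[Fa2]{Fa} G. Faltings, A $p$-adic Simpson correspondence, Adv. Math. 198 (2005), 847--862.

\bibitem[HW]{HW} M. A. Hahn, A. Werner, Strongly semistable reduction of syzygy bundles on plane curves, arXiv:1907.02466.

\bibitem[He1]{He1} B. Heuer, Line bundles on rigid spaces in the $v$-topology, Forum Math. Sigma 10 (2022); arXiv:2012.07918.

\bibitem[He2]{He2} B. Heuer, A geometric $p$-adic Simpson correspondence in rank one, arXiv:2207.13657.

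\bibitem[He3]{He3} B. Heuer, A $p$-adic Simpson correspondence for smooth proper rigid varieties, Invent. Math. 240 (2025).

\bibitem[LSZ1]{LSZ1} G. Lan, M. Sheng, K. Zuo, Nonabelian Hodge theory in positive characteristic via exponential twisting, Math. Res. Lett. 22 (2015), 859--879.

\bibitem[LSZ2]{LSZ2} G. Lan, M. Sheng, K. Zuo, Semistable Higgs bundles, periodic Higgs bundles and representations of algebraic fundamental groups, J. Eur. Math. Soc. 21 (2019), 3053--3112.

\bibitem[La]{La} S. Langton, Valuative criteria for families of vector bundles on algebraic varieties, Ann. of Math. 101 (1975), 88--110.

\bibitem[Mi]{Mi} Y. Miyaoka, The Chern classes and Kodaira dimension of a minimal variety, Adv. Stud. Pure Math. 10 (1987), 449--476.

\bibitem[Mo]{Mo} S. Mochizuki, A theory of ordinary $p$-adic curves, Publ. Res. Inst. Math. Sci. 32 (1996).

\bibitem[OV]{OV} A. Ogus, V. Vologodsky, Nonabelian Hodge theory in characteristic $p$, Publ. Math. IH\'ES 106 (2007), 1--138.

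\bibitem[Os]{Os} B. Osserman, Mochizuki's crys-stable bundles: a lexicon and applications, Publ. Res. Inst. Math. Sci. 43 (2007).

\bibitem[SZZ]{SZZ} M. Sheng, J. Zhang, K. Zuo, Higgs bundles over the good reduction of a quaternionic Shimura curve, J. Reine Angew. Math. 671 (2012).

\bibitem[Xu]{Xu} D. Xu, Parallel transport for Higgs bundles over $p$-adic curves, with an appendix by T. He and D. Xu, arXiv:2201.06697.

\bibitem[XZ]{XZ} D. Xu, X. Zhu, $p$-adic representations for rank-two nilpotent Higgs bundles, arXiv:2611.39643.

\bibitem[Zh]{Zh} S.-W. Zhang, Heights and energies of nef line bundles. II. Fibrations over curves, arXiv:2611.23739.

\end{thebibliography}

\end{document}
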